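\documentclass[a4paper,11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,stmaryrd,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\PCF}{$\mathrm{PCF}\langle\vec X\rangle$}
\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\tr}[1]{\lceil #1\rceil}
\newcommand{\tick}[1]{\checkmark_{\!#1}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\sh}{\mathrm{sh}}

\title{Finitary Higher-Order Programs Can Be Run\\ in Time Polynomial in Their Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
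\maketitle

\begin{abstract}
The most likely runs of a higher-order probabilistic program are found among those of bounded \emph{degree}, that is, with a bounded number of random choices. This does not yet make inference feasible: even over the Booleans, the length of a single run can be a tower of exponentials in its degree. We show that this cost can always be removed. Every recursion scheme of order $k$, safe or not, can be compiled into a scheme of order at most $k$ that generates the same tree and reaches each node of depth $N$ in $O(N^k)$ steps. Hence every deterministic collapsible pushdown language is in $\mathsf P$, whereas nondeterministic ones can be $2$-$\mathsf{EXPTIME}$-complete. For a finitary probabilistic program of any order, a run can be replayed or sampled in time polynomial in its degree and its output. Given a unary bound on the tropical degree, most likely explanations and minimal Newton polytopes can be computed in polynomial time with an $\mathsf{NP}$ oracle. Checking, finding and counting explanations are hard for $\mathsf P$, $\mathsf{NP}$ and $\#\mathsf P$ already at order $2$.
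\end{abstract}

\section{Introduction}

\paragraph{From Most Likely Runs to the Cost of One Run}
In a hidden Markov model, finding the most likely explanation of an observation is a tropical computation, and its dependence on the parameters is described by a Newton polytope \cite{PS}. Barbarossa and Pistone \cite{BP} extended this picture to a higher-order language, \PCF. They consider two tasks:
\begin{itemize}
\item[(I1)] given an observation and values of the parameters, find a most likely trajectory;
\item[(I2)] given a trajectory, describe the parameter values for which it is most likely.
\end{itemize}
They prove that only trajectories with at most $\mathfrak d$ choices matter, for a finite $\mathfrak d$ called the \emph{tropical degree}, and that the relevant polytopes have size polynomial in $\mathfrak d$. Their inference procedure comes with efficiency guarantees for affine reductions, which never duplicate an argument.

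Outside the affine case there is an obstacle that has no analogue for graphical models. The degree counts the choices of a run and ignores the computation between them. With unrestricted integers that computation is arbitrary. In the \emph{finitary} fragment, with Booleans, higher-order functions and recursion, it can still take a tower of exponentially many steps. So it is not clear that even \emph{one given} trajectory of small degree can be checked efficiently.

\paragraph{The Complexity of Higher-Order Languages}
The reduction tree of a finitary program is generated by a higher-order recursion scheme. Checking a trajectory means following one branch of this tree. In terms of automata, it is the membership problem for a fixed deterministic collapsible pushdown automaton \cite{HMOS}.

For order $k$, model checking solves this problem in $(k-1)$-fold exponential time \cite{KO}. Better bounds are known under restrictions. The languages of \emph{safe} schemes, even nondeterministic ones, are in $\mathsf{NP}$ and in linear space \cite{IM,EIM}. Unsafe word languages of order $3$ are context-sensitive \cite{KIT}. These bounds do not extend to all schemes: a recent preprint gives a nondeterministic scheme of order at most $7$ whose language is $2$-$\mathsf{EXPTIME}$-complete \cite{NCS}. For deterministic automata of arbitrary order we know of no earlier polynomial bound, even under safety.

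\paragraph{Polynomial Delay at Every Order}
Our main result, Theorem~\ref{thm:main}, is a speed-up theorem. Every scheme of order $k$ can be compiled into a scheme of order at most $k$, with the same tree, in which ordinary call-by-name evaluation reaches any node of depth $N$ in $O(N^k)$ steps. Divergence is detected within the same bound. The compiled scheme does not depend on the branch that will be followed. It follows that all deterministic collapsible pushdown languages are in $\mathsf P$ (Corollary~\ref{cor:cpda}).

For programs whose types have bounded size, compilation takes linear time and the running time is linear in the size of the program (Corollary~\ref{cor:uniform}). The constants grow non-elementarily with the types. This cannot be avoided, since evaluating simply typed Boolean terms is already non-elementary \cite{Statman}.

\paragraph{Statistical Inference via the Degree}
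Given a bound $d$ on the tropical degree, tasks (I1) and (I2) can now be solved in time polynomial in $d$ and in the length of the observation, with an $\mathsf{NP}$ oracle (Theorem~\ref{thm:inference}). They are $\mathsf{NP}$-hard for a single program of order $2$ (Proposition~\ref{prop:hard}). Thus, once the degree is taken as a parameter, raising the order beyond $2$ changes only the polynomial overhead. By \cite{NCS}, the dependence on the degree cannot be dropped.

\paragraph{Outline of the Paper}
Section~\ref{sec:lang} defines schemes and finitary programs. Section~\ref{sec:overview} explains the construction on an example. Section~\ref{sec:calculus} introduces a type discipline that guarantees polynomial delay. Sections~\ref{sec:shapes} and~\ref{sec:translation} show that every scheme can be translated into this discipline. Section~\ref{sec:inference} gives the consequences for inference, and Section~\ref{sec:conc} discusses related and future work.

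\section{Finitary Programs and Recursion Schemes}\label{sec:lang}

\subsection{Schemes and Their Evaluation}

A simple type has the form $A_1\to\dots\to A_m\to o$. Its \emph{order} is $0$ if $m=0$, and otherwise one more than the largest order of an $A_i$. We fix a ranked alphabet of \emph{terminals}. We write $[1,n]$ for the set of integers $c$ with $1\le c\le n$, allowing $n=\infty$.

\begin{definition}
\emph{Bodies} $t$ and \emph{abstractions} $U$ are the simply typed $\eta$-long normal forms
\[
t::=\bot\mid a\,t_1\cdots t_r\mid x\,U_1\cdots U_m,
\qquad\qquad
U::=\lambda y_1\dots y_m.\,t .
\]
Here $a$ is a terminal of rank $r$, the symbol $x$ is a variable or a nonterminal, bodies have type $o$, and $m$ may be $0$. A body of the third form is a \emph{call}. A \emph{scheme} is a finite set of equations $F=U_F$, one for each nonterminal $F$, where $U_F$ has the type of $F$ and no free variables. It has a start symbol $S:o$. Its \emph{order} is the largest order of the type of a nonterminal.
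\end{definition}

We interpret $o$ as the domain of finite and infinite trees, possibly with leaves $\bot$, and arrows as spaces of continuous functions. The \emph{tree} of a scheme is the value of $S$ in the least solution of its equations. In examples we omit $\eta$-expansions.

Schemes are evaluated by the usual environment machine (cf.~\cite{SW}). A \emph{closure} is a pair $(U,\rho)$, where $\rho$ maps the free variables of $U$ to closures. A nonterminal $F$ stands for the closure $(U_F,\emptyset)$. A state is a pair $(t,\rho)$, and the initial state is $(S,\emptyset)$.
\begin{itemize}
\item If $t=x\,U_1\cdots U_m$ and $x$ stands for $(\lambda\vec y.s,\rho')$, the machine \emph{creates} the closures $(U_i,\rho)$ and \emph{enters} the closure of $x$. The next state is $(s,\rho'[y_i\mapsto(U_i,\rho)]_{i\le m})$.
\item If $t=a\,t_1\cdots t_r$, the machine \emph{reports} $a$. Given a direction $i$, it continues with $(t_i,\rho)$.
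\item If $t=\bot$, the machine stops.
\end{itemize}
The machine reports the labels along the chosen branch of the tree. At a leaf $\bot$, it stops or makes calls forever. For a fixed scheme, each step takes constant time on a pointer machine.

\begin{definition}
A scheme has \emph{delay} $f:\N\to\N$ if the following holds for every node of depth $N$ of its tree. Driven towards that node, the machine reports its label, or stops if the label is $\bot$, after at most $f(N)$ steps in total.
\end{definition}

\begin{remark}
Ordinary applicative schemes become schemes in our sense by $\eta$-expansion. Conversely, one can name each abstraction that occurs as an argument by a new nonterminal, which takes its free variables as extra parameters. This preserves the order and turns each call into one head rewriting step. So our results also hold for the ordinary format.
\end{remark}

\subsection{Finitary \PCF\ and Its Trajectories}\label{sec:pcf}

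The \emph{finitary fragment} of \PCF\ has the types built from $\mathrm{Bool}$. Its terms are built from $\mathsf 0,\mathsf 1,\mathsf{ifz}$, variables, abstraction, application, the fixpoint $\mathrm Y$, and choices $M\oplus_{X_i}N$ with parameters $X_1,\dots,X_n$. To model observed sequences, we add a command $\mathsf{out}_a(M)$, which emits the letter $a$ and continues as $M$.

We use the standard call-by-name encoding of $\mathrm{Bool}$ as $o\to o\to o$ (cf.~\cite{KDG}):
\begin{gather*}
\mathsf 0^*=\lambda xy.x,\qquad \mathsf 1^*=\lambda xy.y,\qquad
\mathsf{ifz}(M,N,P)^*=\lambda\vec z.\,M^*(N^*\vec z)(P^*\vec z),\\
(M\oplus_{X_i}N)^*=\lambda\vec z.\,\mathsf c_i\,(M^*\vec z)(N^*\vec z),\qquad
\mathsf{out}_a(M)^*=\lambda\vec z.\,a\,(M^*\vec z).
\end{gather*}
A closed term $M:\mathrm{Bool}$ gives a scheme with one nonterminal $F_N$ for each subterm $N$, taking the free variables $\vec v$ of $N$ as parameters. The equation of $F_N$ applies the top constructor of $N$ to the nonterminals of its immediate subterms. In particular,
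\[
F_{\mathrm YN}=\lambda\vec v\vec z.\,F_N\,\vec v\,(F_{\mathrm YN}\,\vec v)\,\vec z .
\]
The start equation is $S=F_M\,\mathsf e_0\,\mathsf e_1$, for two terminals of rank $0$. The tree of this scheme is the reduction tree of $M$. The \emph{width} of $M$ is the largest size of the type of some $F_N$.

More generally, a \emph{program} is any scheme whose terminals are binary choices $\mathsf c_i$, unary letters and nullary results. A \emph{trajectory} is a branch that ends in a result. It is determined by the word $\theta\in\{0,1\}^*$ of its choices, and its \emph{degree} is $|\theta|$. Its \emph{monomial} $\mu(\theta)\in\N^{2n}$ counts the left and right turns at each $\mathsf c_i$. Its \emph{observation} is the word formed by its letters and its result. The trajectories with observation $w$ are the \emph{explanations} of $w$.

Let $\mathcal S_w$ be the set of monomials of the explanations of $w$. If $z\in[0,\infty]^{2n}$ lists the negative log-probabilities of the turns, a most likely explanation is one that attains
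\[
\inf\{\mu\cdot z\mid \mu\in \mathcal S_w\}.
\]
By Dickson's lemma, a finite subset of $\mathcal S_w$ gives the same infimum for all $z$. Following \cite{BP}, the \emph{tropical degree} $\mathfrak d_w$ is the least $d$ such that the monomials of degree at most $d$ suffice.

\section{Can a Higher-Order Program Be Run in Polynomial Time?}\label{sec:overview}

\begin{example}\label{ex:tower}
Consider the following program of order $3$, where $f:o\to o$:
\begin{gather*}
T=\lambda fx.\,f(fx),\qquad P=\lambda\varphi fx.\,\varphi(\varphi f)\,x,\qquad C=\lambda x.\,\mathsf c\,x\,\mathsf e,\\
R=\lambda\varphi.\,\mathsf c\,(R(P\varphi))\,(\varphi\,C\,\mathsf e),\qquad S=R\,T .
\end{gather*}
After $j$ left turns and one right turn, the program evaluates $P^jT\,C\,\mathsf e$. Since $P^jT$ is the $2^j$-fold composite of $T$, at least $2^j$ calls precede the next choice. Each further order adds one exponential. These calls cannot simply be deleted, because each of them prepares work that some longer trajectory needs.
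\end{example}

The idea is to split every function into a small initial part, its \emph{wrapper}, and closures for the rest, which fill the \emph{slots} of the wrapper. Wrappers are inlined at compile time, and only the contents of slots are passed at run time. In the example we write
\[
T\,f\,x=f(\widehat T f x),\qquad\text{where }\widehat T=\lambda fx.\,fx .
\]
Suppose that $\varphi$ has this same wrapper, with slot $\widehat\varphi$. Then
\begin{equation}\label{eq:P}
P\,\varphi\,f\,x=f\big(\widehat\varphi\,f\,(\widehat P\,\widehat\varphi\,f\,x)\big),
\qquad\text{where }\widehat P=\lambda\widehat\varphi fx.\,\widehat\varphi\,\big(\lambda y.f(\widehat\varphi fy)\big)\,x .
\end{equation}
So $P\varphi$ has this wrapper too, with slot $\lambda fx.\,\widehat\varphi f(\widehat P\widehat\varphi fx)$. The next choice is now reached at once, and the one after it in $O(j)$ calls.

In general, the choice of where to stop a wrapper has to meet two opposite demands. Wrappers must be short, so that there are finitely many and recursion can be compiled. They must also be long enough that slots are entered rarely.

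We measure the second demand with ghost instructions called \emph{ticks}. A slot that hands control to one of its own parameters must first perform a tick, whose colour is the level of that parameter. In the example, $\widehat T$ performs a tick of colour $1$ and $\widehat P$ a tick of colour $2$. Types will ensure that two ticks of equal colour are separated by a terminal or by a tick of smaller colour. This bounds the number of ticks between two terminals. Between ticks, control only moves to older closures, and a counting argument by levels gives the polynomial bound.

\section{A Calculus of Levels and Ticks}\label{sec:calculus}

\subsection{The Type Discipline}

\begin{definition}
A \emph{level type} is an expression $\tau=(n,D;\tau_1,\dots,\tau_m)$, where $n\in\N$ is its \emph{level}, $D\subseteq[1,n-1]$, and the \emph{parameter types} $\tau_i$ are level types of level less than $n$.
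\end{definition}

The underlying simple type $|\tau|=|\tau_1|\to\dots\to|\tau_m|\to o$ has order at most $n$. In this section variables and nonterminals carry level types, and we write $D(x)$ for the set in the type of $x$. The level of a call is the level of its head.

We add bodies $\tick c\,t$, for $c\ge1$, called \emph{ticks of colour $c$}. A tick denotes the identity, and the machine steps from $\tick c\,t$ to $t$. The \emph{height} and the \emph{record set} of a body are given by the following table.
\[
\begin{array}{c|c|c}
t & \hgt(t) & \rec(t)\\\hline
\bot,\quad a\,\vec t & \infty & \emptyset\\
\tick c\,s & \infty & \{c\}\cup(\rec(s)\cap[1,c-1])\\
x\,\vec U & \text{level of }x & D(x)
\end{array}
\]
We say that $t$ is \emph{$c$-ready} if $\hgt(t)\ge c$ and $c\notin\rec(t)$. Intuitively, for $c\le\hgt(t)$, the set $\rec(t)$ contains $c$ when the first tick of colour at most $c$ performed by $t$ may have colour exactly $c$.

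\begin{definition}\label{def:wf}
Let $g\in\N\cup\{\infty\}$. We write $\vdash_g t$ if $\rec(t)\subseteq[1,g]$ and one of the following holds:
\begin{itemize}
\item $t=\bot$;
\item $t=a\,t_1\cdots t_r$, with $\vdash_\infty t_i$ for all $i$;
\item $t=\tick c\,s$, where $\vdash_\infty s$ and $s$ is $c$-ready;
\item $t=x\,U_1\cdots U_m$, where $x$ has type $(n,D;\tau_1,\dots,\tau_m)$ and $\vdash_{\max(g,n)}U_i:\tau_i$ for all $i$.
\end{itemize}
We write $\vdash_g\lambda\vec y.s:(n,D;\vec\tau)$ if the variables $\vec y$ have types $\vec\tau$ and
\[
\vdash_{\max(g,n)}s,\qquad \hgt(s)\ge n,\qquad \rec(s)\cap[1,n]\subseteq D .
\]
\end{definition}

The index $g$ records the greatest height met above the current position. It is needed only for the translation, and plays no role in the cost analysis. Both judgements remain true when $g$ increases. For a variable $x$ of type $\tau$, let $\eta(x)=\lambda\vec y.\,x\,\eta(\vec y)$. By induction on $\tau$ we have $\vdash_0\eta(x):\tau$.

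\subsection{Substitution}

We write $t\{\vec U/\vec x\}$ for hereditary substitution \cite{WCPW}, that is, substitution followed by normalisation. It commutes with all constructors, except that for $U_i=\lambda\vec y.s$,
\[
(x_i\,\vec V)\{\vec U/\vec x\}=s\{\vec V'/\vec y\},\qquad\text{where }\vec V'=\vec V\{\vec U/\vec x\}.
\]
The definition is by induction on the largest level of $\vec x$, and then on the term. The result has the same denotation as the ordinary substitution.

\begin{lemma}\label{lem:subst}
Suppose $\vdash_g U_i:\tau_i$ for each $i$, where $\tau_i$ is the type of $x_i$. Let a prime denote the result of applying $\{\vec U/\vec x\}$.
\begin{enumerate}
\item If $\vdash_g t$, then $\vdash_g t'$, $\hgt(t')\ge\hgt(t)$, and $\rec(t')\cap[1,\hgt(t)]\subseteq\rec(t)$.
\item If $\vdash_g V:\tau$, then $\vdash_g V':\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the induction that defines substitution, for all $g$ at once. The hypothesis on $\vec U$ remains true at larger indices.

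For (2), let $V=\lambda\vec y.s$ have type $(n,D;\vec\tau)$, and apply (1) to $s$ at index $\max(g,n)$. We get $\vdash_{\max(g,n)}s'$ and $\hgt(s')\ge\hgt(s)\ge n$. We also get $\rec(s')\cap[1,n]\subseteq\rec(s)\cap[1,n]\subseteq D$.

For (1), the cases of $\bot$, of terminals, and of calls whose head is not in $\vec x$ follow directly from the induction hypothesis. If $t=\tick c\,s$, then $\vdash_\infty s'$, $\hgt(s')\ge c$ and $\rec(s')\cap[1,c]\subseteq\rec(s)$. So $s'$ is $c$-ready and $\rec(t')\subseteq\rec(t)$, as required.

Finally, let $t=x_i\vec V$, where $x_i$ has type $(n,D;\vec\tau)$ and $U_i=\lambda\vec y.s$. Put $g'=\max(g,n)$. By (2), the abstractions $\vec V'$ have types $\vec\tau$ at index $g'$. We also have $\vdash_{g'}s$. The variables $\vec y$ have level less than $n$, so the outer induction hypothesis applies to $t'=s\{\vec V'/\vec y\}$. It gives
\[
\vdash_{g'}t',\qquad \hgt(t')\ge\hgt(s)\ge n,\qquad \rec(t')\cap[1,n]\subseteq D=\rec(t).
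\]
It remains to lower the index from $g'$ to $g$. An element of $\rec(t')$ that is at most $n$ lies in $D\subseteq[1,g]$. An element greater than $n$ is at most $\max(g,n)$, hence at most $g$. The other conditions for $\vdash_g t'$ depend on $g$ only through $\max(g,\hgt(t'))$, which equals $\max(g',\hgt(t'))$.
\end{proof}

\subsection{Well-Formed Schemes Have Polynomial Delay}

Let $k\ge1$. A scheme with ticks is \emph{$k$-well-formed} if all its ticks have colour less than $k$, and each nonterminal $F$ has a type $\tau_F$ of level at most $k$ with $\vdash_0U_F:\tau_F$.

A \emph{head cycle} is a cyclic sequence of nonterminals in which the body of each equation is a call to the next nonterminal. The nonterminals of a head cycle denote $\bot$ in every approximant of the least solution. We can therefore replace their bodies by $\bot$, which preserves both the tree and well-formedness.

\begin{proposition}\label{prop:cost}
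Consider a $k$-well-formed scheme without head cycles. Suppose that it has $q$ nonterminals, and that its calls have at most $r$ arguments, where $r\ge1$. After erasing its ticks, it has delay $C\,q\,(N+1)^k$, where $C$ depends only on $k$ and $r$.
\end{proposition}

\begin{proof}
We run the machine with the ticks left in place; erasing them does not change the calls. Throughout the run, a variable of type $\tau$ stands for a closure whose abstraction has type $\tau$. Consider any finite initial part of a run with at most $N$ reports. It suffices to bound its length.

\emph{Step 1: between two ticks of colour $c$ there is a report or a tick of smaller colour.}
After a tick of colour $c$, the current body is $c$-ready. Let $t$ be any $c$-ready body.
\begin{itemize}
\item If $t$ is a call to $x$, then $x$ has some level $n\ge c$, and $c\notin D(x)$. The next body $s$ satisfies $\hgt(s)\ge n$ and $\rec(s)\cap[1,n]\subseteq D(x)$, so it is $c$-ready.
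\item If $t=\tick{c'}s$, then $c'\ne c$, because $c\notin\rec(t)$. If $c'>c$, then $\hgt(s)\ge c'$ and $\rec(s)\cap[1,c'-1]\subseteq\rec(t)$, so $s$ is $c$-ready.
\end{itemize}
This proves the claim.

Now take a word over $j$ colours in which equal colours are always separated by a smaller one. Its smallest colour occurs at most once, so by induction its length is at most $2^j-1$. Hence any part of the run without reports has fewer than $2^{k-1}$ ticks. Call a maximal sequence of consecutive calls a \emph{stretch}. There are at most $E=2^{k-1}(N+1)$ stretches.

\emph{Step 2: no closure is entered twice in a stretch.}
Suppose that the machine enters a closure $(\lambda\vec y.s,\rho)$ of level $n$, and that $s$ is a call. The head of $s$ has level at least $n$, so it is not one of the $\vec y$. It is therefore a nonterminal, or a variable that $\rho$ maps to a closure created strictly earlier. If the closure entered is itself a nonterminal, then $\rho$ is empty and the head is again a nonterminal. So a stretch visits older and older closures, and then only nonterminals. The latter are distinct, since there is no head cycle.

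\emph{Step 3: counting.}
Let $K_n$ be the number of calls of level at least $n$, so that $K_{k+1}=0$. A closure of level at least $n$ is a nonterminal, or was created by a call of level greater than $n$. There are at most $q+rK_{n+1}$ such closures. By Step 2,
\[
K_n\le E\,(q+rK_{n+1}),\qquad\text{and therefore}\qquad K_1\le k\,q\,r^{k-1}E^k .
\]
A created closure $(s,\rho)$ of level $0$ has no parameters. Once it is entered, the environment is $\rho$, from which only older closures can be reached. So it is never entered again. Nonterminals are entered at most once per stretch. Hence there are at most $rK_1+qE$ calls of level $0$, and the bound follows.
\end{proof}

\section{Wrappers and Shapes}\label{sec:shapes}

\subsection{Cutting a Body}

\begin{definition}\label{def:wrapper}
Let $n\in\N$, and let $\vec z$ be a list of variables of level less than $n$. An \emph{$n$-wrapper over $\vec z$} is a body $W$, with $\vdash_0W$, built from two kinds of nodes:
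\begin{itemize}
\item \emph{inner nodes}, which are calls of level less than $n$, and whose children are the bodies of their arguments;
\item \emph{exits} $h\,\eta(\vec v)$, where $h$ is a free variable of level $n$, and $\vec v$ lists $\vec z$ followed by the variables bound above this node.
\end{itemize}
Each branch has at most $n^2$ inner nodes. The free variables of $W$ other than $\vec z$ are its \emph{slots}, and each of them occurs once.
\end{definition}

A slot may have level less than $n$, in which case it is the head of an inner node. Such slots handle unsafe functions: a function that passes control to a captured variable of lower level exposes that variable to its callers.

The next lemma is the heart of the construction.

\begin{lemma}[cutting]\label{lem:cut}
Let $\vdash_0t$, and let $\vec z$ be variables of level less than $n$. Call the other free variables and nonterminals of $t$ \emph{outer}. One can compute an $n$-wrapper $W$ over $\vec z$, with slots $\vec h$, and abstractions $\vec H$, such that:
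\begin{enumerate}
\item $\vdash_0H_j:\tau_j$, where $\tau_j$ is the type of $h_j$, and only outer symbols are free in $H_j$;
\item $t$ has the same denotation as $W$ with $\vec h$ interpreted by $\vec H$;
\item every slot of level less than $n$ has the type of an outer symbol.
\end{enumerate}
\end{lemma}

\begin{proof}
We traverse $t$ from the root, descending only through calls of level less than $n$. At a visited position we use the following notation:
\begin{itemize}
\item $u$ is the body at that position;
\item $g$ is the greatest level of a call strictly above it;
\item $\ell$ is the level of the argument whose body is $u$;
\item $\vec v$ lists $\vec z$ followed by the variables bound above it.
\end{itemize}
At the root we put $g=\ell=0$. All the variables $\vec v$ have level less than $n$, and $[1,g]\subseteq[1,n-1]$. By Definition~\ref{def:wf} we have $\vdash_gu$, so $\rec(u)\subseteq[1,g]$. There are three cases.
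\begin{itemize}
\item[(a)] If $\hgt(u)\ge n$, put $u^\circ=u$.
\item[(b)] If $u$ is a call of level $c<n$ with $\ell<c\le g$, put $u^\circ=\tick c\,u$.
\item[(c)] Otherwise, keep the call as an inner node and visit the bodies of its arguments. If its head $x$ is outer, replace this occurrence by a fresh slot of the same type, filled by $\eta(x)$.
\end{itemize}
In cases (a) and (b) we replace $u$ by an exit $h\,\eta(\vec v)$. The fresh slot $h$ has level $n$, set $D(h)=\rec(u^\circ)$, and the types of $\vec v$ as parameter types. It is filled by $H=\lambda\vec v.u^\circ$. Properties (2) and (3), and the statement about free symbols, hold by construction.

\emph{The slots are well typed.}
In case (b), $u$ is $c$-ready, since its head $x$ has level $c$ and $D(x)\subseteq[1,c-1]$. Moreover $\rec(u^\circ)=\{c\}\cup\rec(u)$, and $c\le g$. So in both cases (a) and (b) we have
\[
\vdash_gu^\circ,\qquad \hgt(u^\circ)\ge n,\qquad \rec(u^\circ)\subseteq[1,g]\subseteq[1,n-1].
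\]
The last inclusion shows that the type of $h$ is a legal level type. As $g\le n$, the three facts together show that $H$ has this type at index $0$.

\emph{The wrapper satisfies $\vdash_0W$.}
Inner nodes keep the type of their head. An exit satisfies $\vdash_gh\,\eta(\vec v)$, because $D(h)\subseteq[1,g]$. If the exit is not at the root, we must also check the conditions on the enclosing argument, which has level $\ell$. The exit has height $n>\ell$. Its record set agrees with $\rec(u)$ on $[1,\ell]$, since the colour $c$ added in case (b) is greater than $\ell$. So the enclosing argument keeps its type.

\emph{Branches are short.}
Consider an inner node of level $c$ other than the root. Case (b) did not apply, so $c\le\ell$ or $c>g$. If $c\le\ell$, its level is smaller than that of its parent. If $c>g$, its level exceeds all the levels above it. Along a branch there are at most $n$ such new maxima, counting the root. Each is followed by at most $n-1$ consecutive decreases. This gives at most $n^2$ inner nodes.
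\end{proof}

\begin{example}
Let $f$ have level $1$ and $x$ level $0$. Cutting $f(fx)$ with $n=2$ keeps the first call and applies case (b) to the second. This gives the slot $\widehat T=\lambda fx.\tick1fx$, with $D=\{1\}$.

Now let $\widehat\varphi$ have the type of $\widehat T$, and cut $f(\widehat\varphi f(\widehat\varphi\,(\lambda y.f(\widehat\varphi fy))\,x))$ with $n=3$. The first call to $\widehat\varphi$ is a new maximum and is kept. The second falls under case (b). The result is~\eqref{eq:P}, with a tick of colour $2$ at the start of $\widehat P$.
\end{example}

\subsection{Finitely Many Shapes}

The wrapper of a function depends on the wrappers of its arguments. We therefore describe a function by a table of wrappers.

Fix a finite set $\mathcal A$ of simple types that contains $o$ and contains the argument types of each of its members. By induction on $n$, we define a set $\mathcal T_n$ of level types of level $n$, and a set $\Sh(A)$ of \emph{shapes} for each $A\in\mathcal A$ of order $n$. Each such shape has a list of slots, with types in $\mathcal T_{\le n}=\mathcal T_0\cup\dots\cup\mathcal T_n$.

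\begin{definition}
Let $A=A_1\to\dots\to A_m\to o$ have order $n$. A \emph{shape} $\sigma\in\Sh(A)$ assigns an $n$-wrapper $\sigma(\vec\sigma)$ to every tuple $\vec\sigma\in\Sh(A_1)\times\dots\times\Sh(A_m)$, subject to two conditions:
\begin{itemize}
\item $\sigma(\vec\sigma)$ is a wrapper over the concatenation of fresh copies of the slots of $\sigma_1,\dots,\sigma_m$;
\item its slots of level less than $n$ have types in $\mathcal T_{<n}$.
\end{itemize}
The \emph{slots of $\sigma$} are those of all these wrappers, kept distinct and listed in a fixed order. Shapes are identified up to renaming. The set $\mathcal T_n$ consists of the types of all slots of level $n$ in these shapes.
\end{definition}

For instance, $o$ has just one shape. Its wrapper consists of one slot of level $0$.

\begin{lemma}\label{lem:finite}
The sets $\Sh(A)$ and $\mathcal T_n$ are finite and computable, and $\mathcal T_{\le n}$ is closed under taking parameter types.
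\end{lemma}

\begin{proof}
We use induction on $n$. There are finitely many tuples $\vec\sigma$, so fix one. In the corresponding wrapper, the heads of inner nodes and the bound variables have types in the finite set $\mathcal T_{<n}$. So the branching is bounded, and the depth is bounded by Definition~\ref{def:wrapper}. The type of the head of an exit is determined by its position and by a subset of $[1,n-1]$, and its parameter types lie in $\mathcal T_{<n}$. Hence there are finitely many wrappers up to renaming, and they can be listed.
\end{proof}

\section{The Translation}\label{sec:translation}

Let $\mathcal G$ be a scheme of order at most $k$, where $k\ge1$. Let $\mathcal A$ be the closure of the types of its nonterminals under taking argument types. Every variable and every abstraction of $\mathcal G$ has its type in $\mathcal A$.

\subsection{Translating Terms}

A \emph{context} $\gamma$ assigns to each variable or nonterminal $x:A$ in scope a shape $\gamma(x)\in\Sh(A)$ and a fresh copy $\widehat x$ of its list of slots. We translate a body $t$ into a body $\tr t_\gamma$ of the calculus of Section~\ref{sec:calculus}. We translate an abstraction $U$ into a shape $\sh_\gamma(U)$ and a list $\tr U_\gamma$ of abstractions, one for each slot of that shape.

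\begin{itemize}
\item $\tr\bot_\gamma=\bot$, and $\tr{a\,t_1\cdots t_r}_\gamma=a\,\tr{t_1}_\gamma\cdots\tr{t_r}_\gamma$.
\item For a call $x\,U_1\cdots U_m$, let $W=\gamma(x)\big(\sh_\gamma(U_1),\dots,\sh_\gamma(U_m)\big)$, which is a wrapper over some list $\vec z$. Rename its slots to the corresponding members of $\widehat x$, and put
\[
\tr{x\,U_1\cdots U_m}_\gamma=W\{\tr{U_1}_\gamma,\dots,\tr{U_m}_\gamma/\vec z\}.
\]
\item Let $U=\lambda y_1\dots y_m.t$ have a type of order $n$. For each tuple $\vec\sigma$ of shapes for $\vec y$, apply Lemma~\ref{lem:cut} to $\tr t_{\gamma[\vec y\mapsto\vec\sigma]}$, with this $n$ and with $\vec z=\widehat y_1\cdots\widehat y_m$. The resulting wrapper is the value of $\sh_\gamma(U)$ at $\vec\sigma$. The list $\tr U_\gamma$ collects the abstractions that fill the slots, for all $\vec\sigma$.
\end{itemize}

\begin{lemma}\label{lem:typed}
The translation is well defined. We have $\vdash_0\tr t_\gamma$, and each member of $\tr U_\gamma$ has the type of its slot at index $0$. All free symbols come from the lists $\widehat x$, and all ticks have colour less than $k$.
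\end{lemma}

\begin{proof}
We use induction on the term. Terminals use monotonicity in the index. Calls use $\vdash_0W$ and Lemma~\ref{lem:subst}. Abstractions use Lemma~\ref{lem:cut}. Its outer symbols come from the lists $\widehat x$, so their types lie in $\mathcal T_{\le k}$. By property (3) of that lemma, the table of wrappers is therefore a shape. Ticks are introduced only in case (b), with colour $c<n\le k$.
\end{proof}

We prove correctness with two logical relations, one for each inequality. Let $\bowtie$ be either $\sqsubseteq$ or $\sqsupseteq$. Let $\sigma\in\Sh(A)$, let $\vec d$ be values for its slots, and let $f$ be a value of type $A=A_1\to\dots\to A_m\to o$. By induction on $A$, we write $(\sigma,\vec d)\bowtie f$ if
\[
\sem{\sigma(\sigma_1,\dots,\sigma_m)}(\vec d,\vec e_1,\dots,\vec e_m)\ \bowtie\ f\,f_1\cdots f_m
\qquad\text{whenever }(\sigma_i,\vec e_i)\bowtie f_i\text{ for all }i.
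\]
At type $o$ this just says that $d\bowtie f$.

\begin{lemma}\label{lem:fundamental}
Let $\rho$ and $\widehat\rho$ be valuations with $(\gamma(x),\widehat\rho(\widehat x))\bowtie\rho(x)$ for every $x$ in scope. Then
\[
\sem{\tr t_\gamma}\widehat\rho\ \bowtie\ \sem t\rho
\qquad\text{and}\qquad
\big(\sh_\gamma(U),\sem{\tr U_\gamma}\widehat\rho\big)\ \bowtie\ \sem U\rho .
\]
\end{lemma}

\begin{proof}
We use induction on the term. The case of $\bot$ is trivial, and terminals are monotone. For a call, apply the hypothesis on its head to the arguments, which are related by the induction hypothesis. Since hereditary substitution preserves denotations, this gives the claim.

For $U=\lambda\vec y.t$, take related arguments $(\sigma_i,\vec e_i)\bowtie f_i$ and extend both valuations with them. The induction hypothesis relates the value of $\tr t_{\gamma[\vec y\mapsto\vec\sigma]}$ to $\sem U\rho\,\vec f$. By Lemma~\ref{lem:cut}, the former is the value of the wrapper $\sh_\gamma(U)(\vec\sigma)$ with its slots filled from $\tr U_\gamma$. These fillings do not depend on the $\vec e_i$, so this is the required inequality.
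\end{proof}

\subsection{Translating Recursion}

Divide the nonterminals of $\mathcal G$ into \emph{blocks}, the strongly connected components of the dependency graph. Order the blocks so that each depends only on itself and on earlier ones. The least solution can be computed one block at a time, and we translate the blocks in the same order.

We maintain the following invariant. Each nonterminal $F$ already treated has a shape $\gamma(F)$ and a list $\widehat F$ of new nonterminals, with equations. In the least solutions, $(\gamma(F),\sem{\widehat F})$ is related to $\sem F$ by both $\sqsubseteq$ and $\sqsupseteq$.

Let $\vec F$ be the next block, and let $\Phi$ be the continuous operator defined by its equations, with least fixed point $\vec f$. Define assignments of shapes to this block by
\[
\sigma^0_F=\sh(\lambda\vec y.\bot),\qquad
\sigma^{j+1}_F=\sh_{\gamma[\vec F\mapsto\sigma^j]}(U_F).
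\]
By Lemma~\ref{lem:finite}, there are $b\ge0$ and $p\ge1$ with $\sigma^{b+p}=\sigma^b$. For $0\le i<p$, introduce a list $\widehat F^{\,i}$ of nonterminals that copies the slots of $\sigma^{b+i}_F$. Let $\gamma_i$ extend $\gamma$ by giving each $F$ of the block the shape $\sigma_F^{b+i}$ and the list $\widehat F^{\,i}$. The new equations, read componentwise, are
\begin{equation}\label{eq:rec}
\widehat F^{\,(i+1)\bmod p}=\tr{U_F}_{\gamma_i}\qquad(0\le i<p).
\end{equation}
They are well typed by Lemma~\ref{lem:typed}.

\begin{lemma}\label{lem:rec}
Let $(d^i)_{i<p}$ be the least solution of~\eqref{eq:rec}. Then, componentwise, $(\sigma^{b+i},d^i)\sqsupseteq\vec f$ and $(\sigma^{b+i},d^i)\sqsubseteq\vec f$ for every $i$.
\end{lemma}

\begin{proof}
For $\sqsupseteq$, consider the set of $\vec g$ such that $(\sigma^{b+i},d^i)\sqsupseteq\vec g$ for all $i$. It contains $\bot$ and is closed under directed suprema. By Lemma~\ref{lem:fundamental} and~\eqref{eq:rec}, it is closed under $\Phi$. So it contains $\vec f$.

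For $\sqsubseteq$, Lemma~\ref{lem:fundamental} and induction on $j$ give values $e^j$ with $(\sigma^j,e^j)\sqsubseteq\Phi^j(\bot)$. Wrappers are monotone in their slots, and $\Phi^j(\bot)\sqsubseteq\vec f$. Hence $(\sigma^j,\bot)\sqsubseteq\vec f$ for every $j$.

Now consider the set of families $(c^i)_{i<p}$ such that $(\sigma^{b+i},c^i)\sqsubseteq\vec f$ for all $i$. We have just shown that it contains $\bot$. It is closed under directed suprema, since wrappers are continuous. By Lemma~\ref{lem:fundamental} and $\Phi(\vec f)=\vec f$, it is closed under the operator defined by~\eqref{eq:rec}. So it contains the least solution.
\end{proof}

We continue with the context $\gamma_0$, which satisfies the invariant.

\subsection{The Speed-Up Theorem}

\begin{theorem}\label{thm:main}
Let $k\ge1$. From a scheme $\mathcal G$ of order at most $k$ one can compute a scheme $\mathcal G'$ of order at most $k$, and a constant $C$, such that $\mathcal G'$ has the same tree as $\mathcal G$ and has delay $C\,(N+1)^k$.
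\end{theorem}

\begin{proof}
Translate all the blocks. The start symbol $S:o$ has a single slot $\widehat S$, which we take as the new start symbol. By the invariant, $\sem{\widehat S}=\sem S$. By Lemma~\ref{lem:typed}, the new scheme is $k$-well-formed. Remove its head cycles, erase its ticks, and replace each level type $\tau$ by $|\tau|$. The resulting scheme has order at most $k$ and the same tree. Proposition~\ref{prop:cost} bounds its delay.
\end{proof}

\begin{corollary}\label{cor:uniform}
Fix $s\in\N$ and the alphabet. There is $k$, depending only on $s$, such that every closed finitary term $M:\mathrm{Bool}$ of width at most $s$ can be compiled in time $O(|M|)$ into a scheme that generates its reduction tree with delay $O(|M|\,(N+1)^k)$.
\end{corollary}

\begin{proof}
The scheme of Section~\ref{sec:pcf} has $O(|M|)$ equations. Its order $k$, the set $\mathcal A$ and the size of each equation are bounded in terms of $s$. Each block consists of one nonterminal, so $b+p$ is at most the number of shapes of its type. Each block is therefore translated in constant time, into boundedly many equations of bounded size. Head cycles are found in linear time. Apply Proposition~\ref{prop:cost} with $q=O(|M|)$.
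\end{proof}

For automata we use the theorem of Hague, Murawski, Ong and Serre \cite{HMOS}: deterministic collapsible pushdown automata of order $k$ generate the same trees as recursion schemes of order $k$. A computation that never emits a node gives a leaf $\bot$.

\begin{corollary}\label{cor:cpda}
Every language accepted by a deterministic collapsible pushdown automaton of order $k$, with arbitrary silent moves, is recognised in time $O(N^k)$ on a pointer machine. In particular, it is in $\mathsf P$.
\end{corollary}

\begin{proof}
Turn the acceptor into a tree generator (cf.~\cite[Section 3]{Parys20}). A reading step emits a node with one child for each letter. The first visit to an accepting state after each reading step, or after the start, emits a unary node $\mathsf{acc}$. This needs one extra bit of control state.

A word $u$ is accepted exactly when the branch that follows $u$ through the reading nodes exists and continues with $\mathsf{acc}$. The nodes concerned have depth at most $2|u|+1$. Apply \cite{HMOS} and Theorem~\ref{thm:main}.
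\end{proof}

In the same way, the $N$-th letter of any infinite word generated by a scheme of order $k$ can be computed in time $O(N^k)$.

\section{Solving Tasks (I1) and (I2)}\label{sec:inference}

In this section the alphabet and the number $n$ of parameters are fixed. The program is either a fixed scheme, or a finitary term of bounded width that is given as part of the input. Let $\mathcal S_w^{\le d}$ be the set of monomials in $\mathcal S_w$ of degree at most $d$. Following \cite{BP}, the \emph{minimal Newton polytope} of a finite set of monomials is spanned by the coordinatewise minimal vertices of its convex hull.

\begin{theorem}\label{thm:inference}
Let $w$ be an observation, and let $d$ be given in unary.
\begin{enumerate}
\item Whether a given word $\theta$ is an explanation of $w$ can be decided in polynomial time.
\item Deciding whether $w$ has an explanation of degree at most $d$ is in $\mathsf{NP}$. Counting these explanations is in $\#\mathsf P$.
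\item In polynomial time with an $\mathsf{NP}$ oracle, one can compute $\mathcal S_w^{\le d}$, an explanation for each of its monomials, and its minimal Newton polytope. If $d\ge\mathfrak d_w$, this solves \textup{(I1)} for all rational parameter values, and \textup{(I2)}, exactly.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), compile the program by Theorem~\ref{thm:main} or Corollary~\ref{cor:uniform}. Run the machine with the directions $\theta$, comparing its letters and its result with $w$. At most $|\theta|+|w|$ reports are needed. This run also computes $\mu(\theta)$. Part (2) follows by guessing $\theta$.

For (3), there are at most $(d+1)^{2n}$ monomials of degree at most $d$. For each of them, ask the oracle whether it is the monomial of an explanation, and if so find one by prefix search. The convex hull of the resulting points is computed in polynomial time, since the dimension is fixed.

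If $d\ge\mathfrak d_w$, then for every $z$ the infimum of $\mu\cdot z$ over $\mathcal S_w$ equals its minimum over $\mathcal S_w^{\le d}$. For (I1), we evaluate these polynomially many monomials at the given rational probabilities and return an explanation for the largest. For (I2), an explanation $\theta$ is most likely at $z$ exactly when $\mu(\theta)\cdot z\le\nu\cdot z$ for all $\nu\in\mathcal S_w^{\le d}$. This is an explicit system of polynomially many linear inequalities.
\end{proof}

Running the compiled program with random directions also gives an exact sampler. Its running time on each trajectory is polynomial in the number of choices and letters.

The complexity classes in Theorem~\ref{thm:inference} are already needed at order $2$. The construction below is a variant of the classical hardness results for stack and indexed languages \cite{Rounds}.

\begin{proposition}\label{prop:hard}
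There is a program of order $2$, with one parameter, for which the problem in Theorem~\ref{thm:inference}(1) is $\mathsf P$-complete, and the problems in Theorem~\ref{thm:inference}(2) are $\mathsf{NP}$-complete and $\#\mathsf P$-complete. For this program, \textup{(I1)} is $\mathsf{NP}$-hard even when a bound $d\ge\mathfrak d_w$ is supplied in unary.
\end{proposition}

\begin{proof}
We use two letters $\mathtt 0,\mathtt 1$ and one result $\mathsf e$. The nonterminal $V=\lambda xy.\,\mathsf c\,(\mathtt 0\,x)(\mathtt 1\,y)$ makes a choice and reveals it. A list of bits is represented by a function $l:o\to o\to o$, built from
\[
\mathit{Nil}=\lambda xy.\bot,\qquad
B_0=\lambda lxy.\,V\,x\,(l\,x\,y),\qquad
B_1=\lambda lxy.\,V\,y\,(l\,x\,y).
\]
After the observation $\mathtt 1^i\mathtt 0$, the term $l\,x\,y$ continues as $x$ or as $y$, according to whether entry $i$ of the list is $0$ or $1$. Put $S=G\,\mathit{Nil}$, let $G_b=\lambda l.\,G\,(B_b\,l)$ for $b\in\{0,1\}$, and let
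\[
G=\lambda l.\;V\,\big(\mathsf c\,(G_0l)(G_1l)\big)\,
\Big(V\,\big(l\,(l\,(G_1l)(G_1l))\,(l\,(G_1l)(G_0l))\big)\,(l\,\bot\,\mathsf e)\Big).
\]
On observation $\mathtt 0$, the program adds a hidden random bit to the front of the list. On $\mathtt{10}\,\mathtt 1^i\mathtt 0\,\mathtt 1^j\mathtt 0$, it adds the NAND of entries $i$ and $j$. On $\mathtt{110}$, it terminates if the latest entry is $1$, and otherwise reaches $\bot$.

A NAND circuit is thus translated in logarithmic space into an observation $w$ whose explanations are in bijection with its satisfying assignments. They all have the same degree, which is at most $2|w|$. Given an assignment, the corresponding word $\theta$ is also computable in logarithmic space. The claims follow by reduction from circuit value, circuit satisfiability and counting satisfying assignments.
\end{proof}

\begin{remark}
The degree bound is necessary. Take the nondeterministic scheme of \cite{NCS}, and read its choices as probabilistic. Deciding whether an observation has any explanation at all is then $2$-$\mathsf{EXPTIME}$-hard. By the time hierarchy theorem, no algorithm solves this in time polynomial in $|w|$, even with an $\mathsf{NP}$ oracle.
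\end{remark}

\section{Conclusion}\label{sec:conc}

\paragraph{Related Work}
The tropical degree, the minimal Newton polytope and tasks (I1) and (I2) for higher-order programs are due to Barbarossa and Pistone \cite{BP}, who build on \cite{PS}. Their results cover full \PCF, where the tropical degree is not computable. Ours concern the finitary fragment, and take a bound on the degree as input. Probabilistic recursion schemes were introduced in \cite{KDG}, and their generating functions are studied in \cite{DFP}. Those works address termination probabilities, and not the cost of an individual run.

The closest complexity results are those on compositions of tree transducers \cite{IM,EIM}, which cover safe schemes, and their extension to low unsafe orders \cite{KIT}. They remove the parts of a computation that do not contribute to a complete finite output. Our compiler has to work without knowing which part of the tree will be explored. The lower bound of \cite{NCS} concerns nondeterministic schemes, whose choices are hidden. Theorem~\ref{thm:main} shows that such hardness comes entirely from the number of hidden choices.

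Several ingredients of the proof have known relatives. Specialising a function to finite descriptions of its arguments, and splitting each argument into several, is a standard type-directed transformation \cite{KIT,AK}. Wrappers recall Greibach normal form \cite{Greibach} and the worker/wrapper transformation \cite{PJL}. Ticks of several colours were suggested by the flags of several orders with which Parys counts the letters produced by a $\lambda$-term \cite{Parys17}. To our knowledge, the discipline of Section~\ref{sec:calculus}, the cutting lemma and the polynomial delay bound are new.

\paragraph{Future Work}
We do not know whether the exponent $k$ in Theorem~\ref{thm:main} is optimal. In our analysis, it comes from chains of closures that pass control to older closures. A data structure that shortcuts these chains might give a nearly linear simulation at every order. Our algorithm uses polynomial space, so it does not decide whether all deterministic collapsible pushdown languages are context-sensitive. Finally, it would be useful to combine the compiler with the Newton polytope operations of \cite{BP}, in order to find classes of non-affine programs for which the $\mathsf{NP}$ oracle is unnecessary.

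\begin{thebibliography}{99}

\bibitem{AK} K.~Asada and N.~Kobayashi. On word and frontier languages of unsafe higher-order grammars. In \emph{ICALP}, 2016.

\bibitem{BP} D.~Barbarossa and P.~Pistone. Tropical mathematics and the lambda-calculus II: Tropical geometry of probabilistic programming languages. arXiv preprint, 2025.

\bibitem{DFP} U.~Dal~Lago, G.~Fiorillo and P.~Pistone. On higher-order probabilistic verification via the weighted relational model of linear logic. arXiv:2604.27986, 2026.

\bibitem{EIM} J.~Engelfriet, K.~Inaba and S.~Maneth. Linear-bounded composition of tree-walking tree transducers: linear size increase and complexity. \emph{Acta Informatica}, 58, 2021.

\bibitem{Greibach} S.~A.~Greibach. A new normal-form theorem for context-free phrase structure grammars. \emph{Journal of the ACM}, 12(1), 1965.

\bibitem{HMOS} M.~Hague, A.~S.~Murawski, C.-H.~L.~Ong and O.~Serre. Collapsible pushdown automata and recursion schemes. \emph{ACM Transactions on Computational Logic}, 18(3), 2017.

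\bibitem{IM} K.~Inaba and S.~Maneth. The complexity of tree transducer output languages. In \emph{FSTTCS}, 2008.

\bibitem{KDG} N.~Kobayashi, U.~Dal~Lago and C.~Grellois. On the termination problem for probabilistic higher-order recursive programs. \emph{Logical Methods in Computer Science}, 16(4), 2020.

\bibitem{KIT} N.~Kobayashi, K.~Inaba and T.~Tsukada. Unsafe order-2 tree languages are context-sensitive. In \emph{FoSSaCS}, 2014.

\bibitem{KO} N.~Kobayashi and C.-H.~L.~Ong. Complexity of model checking recursion schemes for fragments of the modal mu-calculus. \emph{Logical Methods in Computer Science}, 7(4), 2011.

\bibitem{PS} L.~Pachter and B.~Sturmfels. Tropical geometry of statistical models. \emph{Proceedings of the National Academy of Sciences}, 101(46), 2004.

\bibitem{Parys17} P.~Parys. The complexity of the diagonal problem for recursion schemes. In \emph{FSTTCS}, 2017.

\bibitem{Parys20} P.~Parys. On the expressive power of higher-order pushdown systems. \emph{Logical Methods in Computer Science}, 16(3), 2020.

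\bibitem{PJL} S.~L.~Peyton~Jones and J.~Launchbury. Unboxed values as first class citizens in a non-strict functional language. In \emph{FPCA}, 1991.

\bibitem{Rounds} W.~C.~Rounds. Complexity of recognition in intermediate level languages. In \emph{SWAT}, 1973.

\bibitem{SW} S.~Salvati and I.~Walukiewicz. Krivine machines and higher-order schemes. \emph{Information and Computation}, 239, 2014.

\bibitem{Statman} R.~Statman. The typed $\lambda$-calculus is not elementary recursive. \emph{Theoretical Computer Science}, 9(1), 1979.

\bibitem{NCS} \emph{Unsafe higher-order recursion schemes can generate non-context-sensitive word languages}. arXiv:2612.15314, 2026.

\bibitem{WCPW} K.~Watkins, I.~Cervesato, F.~Pfenning and D.~Walker. A concurrent logical framework I: Judgments and properties. Technical Report CMU-CS-02-101, Carnegie Mellon University, 2002.

\end{thebibliography}

\end{document}
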